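\documentclass[leqno,11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ithm}{Theorem}
\theoremstyle{definition}
\newtheorem{idef}{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lf}{\lfloor}
\newcommand{\rf}{\rfloor}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}
\title{The degree and genus of smooth curves in high-dimensional projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Halphen--Castelnuovo problem in $\pr^n$ for every $n\geq200$: we determine all pairs $(d,g)$ that occur as the degree and genus of a smooth, irreducible, nondegenerate curve. There is no restriction on the degree. Every genus occurs up to an explicit bound, and above it the genera are exactly those of certain curves on scrolls and conic bundles. The main step is to show that curves above the bound lie on surfaces of small degree. We do this by constructing, one order at a time, a curve inside the quadrics through a hyperplane section.
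\end{abstract}
\maketitle

\section{Introduction}

The Halphen--Castelnuovo problem asks which pairs $(d,g)$ are the degree and genus of a smooth, irreducible, nondegenerate curve in $\pr^n$. Halphen stated the answer for $n=3$ in 1882, and Gruson--Peskine \cite{gp} proved it a century later. Rathmann \cite{ra} treated $n=4,5$, and Ciliberto \cite{ci} treated $n=6$ and all but finitely many pairs for $n=7$. For general $n$ the problem has remained open; see \cite{lh,pa}. In this paper we answer it for all $n\geq200$.

\subsection{The Halphen--Castelnuovo problem}

We work over $\C$, and curves and surfaces are integral. We say that $(d,g)$ \emph{occurs in} $\pr^n$ if there is a smooth nondegenerate curve of degree $d$ and genus $g$ in $\pr^n$. For $n\leq d\leq2n$ it is classical that this happens exactly when $0\leq g\leq d-n$ or $(d,g)=(2n,n+1)$. We therefore take $d>2n$.

\begin{idef}
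For $0\leq\alpha\leq n-2$ and $s=n-1+\alpha$, set
\[
\pi_\alpha(d,n):=\sum_{l\geq1}\max\Big\{0,\ d-ls+\alpha-1,\ \Big\lf\frac{d-ls}{2}\Big\rf+\alpha\Big\}.
\]
\end{idef}

These are the numbers of Eisenbud--Harris \cite[Ch.~3]{eh}, and $\pi_0$ is Castelnuovo's bound.

\begin{ithm}[Prop.~\ref{prop:nec} + Prop.~\ref{prop:scroll} + Prop.~\ref{prop:conic}]\label{thm:main}
Let $n\geq200$, $d>2n$, $g\geq0$ and $\alpha=\lf(n+1)/3\rf$. Then $(d,g)$ occurs in $\pr^n$ if and only if one of the following holds.
\begin{enumerate}
\item[(i)] $g\leq\pi_\alpha(d,n)$.
\item[(ii)] There are integers $a\geq2$ and $q,c\geq0$ with $q+c<\alpha$ such that, for $s=n-1+q+c$,
\begin{equation}\label{eq:scroll}
g=(a-1)d-\binom a2s+a(q-1)+1.
\end{equation}
If $q>c$ we require $d\geq a(s-2c)$, and if $q>c=0$ we also require $d\leq as+1$.
\item[(iii)] There are integers $b$ and $0\leq\nu\leq3$ with $n=3b+2-\nu$, and integers $a\geq3$ and $0\leq m_1,\dots,m_\nu\leq a$, such that
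\begin{equation}\label{eq:conic}
2g=(a-1)(d-ab-2)+\sum_{i=1}^\nu m_i(a-m_i).
\end{equation}
\end{enumerate}
\end{ithm}

For instance, when $d=2n+3$ the genera are $0,1,\dots,n+5$ and $n+7$. The curves in (ii) lie on possibly singular scrolls over curves of genus $q$, and those in (iii) lie on rational conic bundles.

The closest earlier work for general $n$ concerns existence. Building on Ciliberto \cite{ci} and Ciliberto--Sernesi \cite{cs}, P\u as\u arescu \cite{pa} showed that there are no gaps in a region bounded approximately by $\pi_{\lf n/3\rf}(d,n)$. He conjectured that its complement is the correct `lacunary domain'. Thus the existence statement in (i) is largely known; we include a short proof of the exact form that we need. Theorem~\ref{thm:main} identifies every gap in P\u as\u arescu's lacunary domain.

\subsection{Curves of high genus and surfaces of small degree}

The difficulty in Theorem~\ref{thm:main} is to exclude all other pairs when $d$ is not large compared with $n$. For this we prove the following.

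\begin{ithm}[Thm.~\ref{thm:surface}]\label{thm:intro}
Let $n\geq200$ and $1\leq\alpha\leq(n+1)/3$. A smooth nondegenerate curve in $\pr^n$ of degree $d>2n$ and genus $g>\pi_\alpha(d,n)$ lies on a surface of degree at most $n+\alpha-2$.
\end{ithm}

This is part of a conjecture of Eisenbud--Harris, who proved it for $\alpha=1$, following Fano, and for $d\geq2^{n+1}$ \cite[Ch.~3]{eh}. Petrakiev \cite{pe} proved it for $\alpha=2$.

As in these works and in Reid \cite{re}, we start from rank four quadrics through a hyperplane section. Like Petrakiev, we use the full symmetric monodromy of the section. The additional step is to differentiate a family of such quadrics. This yields a linear recursion, from which we extract jets of every order inside the base locus.

\subsection{Future directions}

We do not settle the problem for $7\leq n<200$. The main loss is an auxiliary integer of order $\sqrt n$ in Theorem~\ref{thm:points}, which must be small compared with $n$. For some small $n$ one would also have to consider further surfaces, such as Veronese embeddings of $\pr^2$.

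\subsection*{Outline}

In \S\ref{sec:points} we study quadrics through a hyperplane section. In \S\ref{sec:surfaces} we describe surfaces of small degree and bound the genus of curves on them. We combine these in \S\ref{sec:high} to prove Theorem~\ref{thm:intro}. We prove Theorem~\ref{thm:main} in \S\ref{sec:list}.

\section{Hyperplane sections and quadrics}\label{sec:points}

\subsection{Castelnuovo theory}

Let $C\subset\pr^n$, $n\geq3$, be a possibly singular nondegenerate curve of degree $d$ and geometric genus $g$. Let $\Gamma\subset\pr^{n-1}$ be a general hyperplane section, and choose a vector representing each of its points. The linear forms on $\pr^{n-1}$ then give an $n$-dimensional subspace $V$ of the algebra $\C^\Gamma$, and $\Gamma\subset V^*$. We fix notation:
\begin{itemize}
\item $ZZ'$ is the span of the products of elements of $Z,Z'\subseteq\C^\Gamma$;
\item $Z_S$ is the subspace of $Z$ vanishing on $S\subseteq\Gamma$, and $\langle S\rangle\subseteq V^*$ is the span of $S$;
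\item $Z^\perp$ is the orthogonal complement for the form $\sum_{p\in\Gamma}f(p)f'(p)$;
\item $N=V^2$, and $I=\ker(\Sym^2V\to N)$ is the space of quadrics through $\Gamma$;
\item $e_l=d-\dim V^l$ and $\gamma=\dim N-(2n-1)$.
\end{itemize}

Ordered general hyperplane sections form an irreducible variety \cite[Ch.~III]{acgh}. Hence a dimension computed by linear algebra from an ordered subset of $\Gamma$, and from general elements of the resulting spaces, depends only on the size of the subset. We refer to this as \emph{symmetry}. In particular $V^l$ and $(V^l)^\perp$ are \emph{uniform}: their restrictions to all subsets of $\Gamma$ have maximal rank. We also use the standard inequalities \cite[Ch.~3]{eh}
\begin{equation}\label{eq:cast}
g\leq\sum_{l\geq1}e_l,\qquad e_{l+j}\leq\max\{0,\ e_l-\dim V^j+1\}.
\end{equation}
The second shows that $\gamma\geq0$ if $e_2>0$.

\begin{thm}\label{thm:points}
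Suppose $e_2>0$. Let $k\geq2$ satisfy $\binom{k+1}2\geq n+\gamma$ and $\sigma:=n-k\geq\gamma+1$. Assume one of the following:
\begin{enumerate}
\item[(A)] $e_3>0$, and either $e_3\geq\sigma$ or $2e_3>e_2-\sigma$;
\item[(B)] $\min\{e_2,\sigma\}\geq2\gamma+k$.
\end{enumerate}
Then the base scheme of $I$ is a smooth curve near each point of $\Gamma$.
\end{thm}

We keep these hypotheses until the theorem is proved. The letter $S$ will denote a set of $\sigma$ points of $\Gamma$.

\begin{lemma}\label{lem:quadric}
Let $q_0\in\Gamma\setminus S$ and let $q\neq q'$ lie in $S$. There is a quadric $Q_{qq'}\in I$ that is singular at each point of $(S\cup\{q_0\})\setminus\{q,q'\}$ and whose bilinear form satisfies $Q_{qq'}(q,q')\neq0$. Consequently $N_S=V_SV$.
\end{lemma}

\begin{proof}
Let $S'=(S\cup\{q_0\})\setminus\{q,q'\}$. Then
\[
\dim\Sym^2V_{S'}=\binom{k+2}2>n+\gamma+k=\dim N_{S'},
\]
so some nonzero $Q\in I$ is singular along $S'$. Since $\Gamma$ spans $V^*$, the bilinear form of $Q$ is nonzero on some pair of distinct points outside $S'$. By symmetry such a quadric exists for the pair $q,q'$.

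Given a quadric through $S$, we can subtract multiples of the $Q_{qq'}$ to make it vanish on $\langle S\rangle$. This proves the last assertion.
\end{proof}

\subsection{Rank four quadrics}

Let $\ell=(\ell_1,\ell_2)$ be a general pair of elements of $V_S$. Neither vanishes anywhere on $\Gamma\setminus S$. For $Z\subseteq\C^\Gamma$ set
\[
\ell Z=\ell_1Z+\ell_2Z,\qquad R(Z)=\{(z_1,z_2)\in Z\oplus Z:\ell_1z_2=\ell_2z_1\}.
\]
On $\Gamma\setminus S$, each element of $R(Z)$ equals $y\ell$ for some function $y$. For pairs we write $\ell\cdot f=\ell_1f_1+\ell_2f_2$.

\begin{lemma}\label{lem:derivative}
If $J\subseteq S$ and $m\in R(V_J)$, then $m_iV_S\subseteq\ell V_J$ for $i=1,2$. Moreover, the evaluation map $R(V)\to(\C^2)^S$ has rank at least $\sigma-\gamma$.
\end{lemma}

\begin{proof}
As $\ell$ is general, the spaces $R(V_J)$ form a vector bundle near $\ell$. Extend $m$ to a local section and differentiate $\ell_1m_2=\ell_2m_1$ in the direction $(v,0)$, where $v\in V_S$. This gives $vm_2=\ell_2\dot m_1-\ell_1\dot m_2\in\ell V_J$. The direction $(0,v)$ treats $m_1$.

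For the second claim we use a stabiliser argument, as in linear versions of Kneser's theorem \cite{mz}. Let $m=y\ell\in R(V_S)$. By the first claim, $y$ preserves $\ell V_S\subset\C^{\Gamma\setminus S}$, and hence so do the indicator functions of its level sets. This subspace is nonzero, is proper because $e_2>0$, and is uniform by symmetry. Such a subspace cannot split along a nontrivial partition of the coordinates. So $y$ is constant, and the kernel of evaluation is $\C\ell$. Finally, $\dim R(V)\geq2n-\dim N_S=\sigma+1-\gamma$.
\end{proof}

Let $U=N^\perp$ and $W=(V^3)^\perp$, so that $VW\subseteq U$ and $VU\subseteq V^\perp$.

\begin{lemma}\label{lem:dual}
If $T\subseteq S$ and $|T|\leq\gamma+1$, then evaluation $R(U)\to(\C^2)^T$ has rank at least $|T|$.
\end{lemma}

\begin{proof}
Assume (A). By symmetry it suffices to find an element of $R(U)$ that is nonzero at exactly one point of $S$. If $e_3\geq\sigma$, then $W$ surjects onto $\C^S$. Take $m\in R(V)$ not vanishing identically on $S$, and multiply it by a suitable element of $W$. If $e_3<\sigma$, then $W_S=0$. We have $\ell W\subseteq U_S$ and $\dim U_S=e_2-\sigma<2e_3$, so $R(W)$ has a nonzero element. It does not vanish identically on $S$, and we multiply it by a suitable element of $V$.

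Assume (B). Since $\ell U\subseteq(V^\perp)_S$, which has dimension $e_2+\gamma+k-1$, we get $\dim R(U)\geq e_2-\gamma-k+1$. An element of $R(U_S)$ is determined by its first entry, so $\dim R(U_S)\leq\max\{0,e_2-\sigma\}$. The rank of evaluation on $S$ is therefore at least
\[
\min\{e_2,\sigma\}-\gamma-k+1\geq\gamma+1.
\]
By symmetry, the rank on a subset of $S$ increases strictly with its size until it reaches the rank on $S$.
\end{proof}

\begin{lemma}\label{lem:pair}
For every $p\in S$ there is $m\in R(V)$ with $m(p)\neq0$ having the following property. Let $T=\{q\in S:m(q)\neq0\}$ and $J=S\setminus T$. If $f\in N_J\oplus N_J$ and $\ell\cdot f=0$, then $m(q)\cdot f(q)=0$ for all $q\in T$.
\end{lemma}

\begin{proof}
For $u\in R(U)$ and $m\in R(V)$, the function $u_1m_2-u_2m_1$ lies in $V^\perp$ and is supported on $S$. It is zero because $V$ surjects onto $\C^S$. Both $R(U)$ and $R(V)$ take nonzero values at every $q\in S$, by the preceding lemmas and symmetry. So their values at $q$ lie on a single line in $\C^2$.

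Each point of $S$ thus imposes at most one condition on $R(V)$. By Lemma~\ref{lem:derivative} we can choose $m$ with $1\leq|T|\leq\gamma+1$, and by symmetry we can arrange that $p\in T$. Given $q\in T$, Lemma~\ref{lem:dual} supplies $u\in R(U)$ with $u(q)=m(q)$ that vanishes on the rest of $T$. The function $u\cdot f$ has sum zero over $\Gamma$, and it vanishes away from $q$.
\end{proof}

\subsection{Constructing a curve}

\begin{proof}[Proof of Thm.~\ref{thm:points}]
Fix $p\in S$ and take $m,T,J$ as in Lemma~\ref{lem:pair}. Applying the same linear substitution to $\ell$ and $m$, we may assume $m(p)=(1,0)$. Write $m=y\ell$ on $\Gamma\setminus S$. By Lemma~\ref{lem:derivative}, for each $v\in V_S$ there are identities
\begin{equation}\label{eq:b}
m_iv=\ell\cdot b_i(v),\qquad b_i(v)\in V_J\oplus V_J.
\end{equation}

\emph{Step 1: the tangent space.}
Suppose $\lambda\in V^*$ satisfies $Q(p,\lambda)=0$ for all $Q\in I$. The quadric $\ell_1m_2-\ell_2m_1$ gives $\ell_2(\lambda)=0$. If also $\ell_1(\lambda)=0$, then \eqref{eq:b} for $i=1$ gives $\lambda\in\langle S\rangle$, and the quadrics $Q_{pq}$ give $\lambda\in\C p$. So the base scheme has tangent space of dimension at most one at $p$. It remains to show that it has unbounded length there.

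\emph{Step 2: a recursion.}
Regard $P=\ell N_J$ and $P_0=\ell N_S$ as spaces of functions on $\Gamma\setminus S$. By \eqref{eq:b} and the equality $N_S=V_SV$, we have $yP_0\subseteq P$. Let $\Lambda_j=\C[\eps]/(\eps^j)$. Call a linear map $\varphi\colon P\to\Lambda_j$ \emph{admissible} if
\[
\varphi(h)=\eps\,\varphi(yh)\quad\text{for all }h\in P_0.
\]
This prescribes each coefficient of $\varphi$ on $P_0$ in terms of the preceding coefficient. Hence every admissible map lifts to an admissible map to $\Lambda_{j+1}$. By Lemma~\ref{lem:pair}, each $q\in T$ defines a functional
\[
\chi_q(\ell\cdot f)=m(q)\cdot f(q)
\]
on $P$, and $\chi_q$ vanishes on $P_0$.

We prove the following by induction on $j$, simultaneously for all choices of $S\ni p$, $\ell$ and $m$.
\begin{itemize}
\item[$(*_j)$] There are $z\in V^*\otimes\Lambda_j$ and $\mu\in\Lambda_j^2$, reducing to $p$ and $(1,0)$, such that $Q(z)=0$ for all $Q\in I$ and such that $\ell\cdot f\mapsto\mu\cdot f(z)$, for $f\in N_J\oplus N_J$, is a well-defined admissible map.
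\end{itemize}
The functional $\chi_p$ gives $(*_1)$. Admissibility for $h=\ell_1^2m_1$ gives $\ell_1(z)=\eps m_1(z)$. So $z$ embeds $\operatorname{Spec}\Lambda_j$ in the base scheme, and the statements $(*_j)$ imply the theorem. By Step 1, the image is the unique subscheme of length $j$ supported at $p$. In particular it does not depend on our choices.

\emph{Step 3: locating the obstruction.}
Assume $(*_j)$. Lift its admissible map to an admissible $\varphi\colon P\to\Lambda_{j+1}$, and lift $z,\mu$ arbitrarily. Extend each map $f\mapsto\varphi(\ell_if)$ from $N_J$ to a map $\varphi_i\colon N\to\Lambda_{j+1}$ that is congruent to $\mu_if(z)$ modulo $\eps^j$. Then
\begin{equation}\label{eq:psi}
\varphi_i(vv')=\mu_i\,v(z)v'(z)+\eps^j\psi_i(v,v')
\end{equation}
for symmetric bilinear forms $\psi_i$ on $V$. By changing the lift of $z$ we may add any symmetric product $p\lambda$, $\lambda\in V^*$, to $\psi_1$ without changing $\psi_2$. By changing the lift of $\mu$ we may add multiples of $p^2$ to either form.

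For $v\in V_S$, admissibility and \eqref{eq:b} give $\varphi_i(vv')=\eps\,(\mu\cdot b_i(v)(z))\,v'(z)$. Comparing with \eqref{eq:psi}, we find
\begin{equation}\label{eq:row}
\psi_i(v,\,\cdot\,)\in\C p\qquad(v\in V_S).
\end{equation}
Similarly, $\ell_1m_2v'=\ell_2m_1v'$ gives $\varphi_1(m_2v')=\varphi_2(m_1v')$, and hence
\begin{equation}\label{eq:cross}
\psi_2(m_1,\,\cdot\,)-\psi_1(m_2,\,\cdot\,)\in\C p.
\end{equation}
By \eqref{eq:row} we can change the lift of $z$ so that $\psi_1\in\Sym^2\langle S\rangle$. For $v\in V_S$, \eqref{eq:cross} now gives $\psi_2(m_1,v)=0$. Since $m_1(p)=1$, \eqref{eq:row} shows that $\psi_2\in\Sym^2\langle S\rangle$ too. Finally, as $\varphi_i$ is defined on $N$,
\begin{equation}\label{eq:obs}
\mu_iQ(z)+\eps^j\psi_i(Q)=0\qquad(Q\in I).
\end{equation}

\emph{Step 4: removing the obstruction.}
If $Q\in I$ vanishes on $\langle S\rangle$, then $Q(z)=0$ in $\Lambda_{j+1}$ by \eqref{eq:obs}. If $Q$ is singular at $p$, then $Q(z)\in\Lambda_{j+1}$ depends only on $z$ modulo $\eps^j$. By Step 2, whether it vanishes is then independent of our choices, including the choice of $S$.

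Let $q\neq q'$ lie in $S\setminus\{p\}$. The quadric $Q_{qq'}$ is singular at $p$ and vanishes on the span of $(S\cup\{q_0\})\setminus\{q\}$. Using this set in place of $S$, we obtain $Q_{qq'}(z)=0$. By \eqref{eq:obs}, the coefficient of $qq'$ in $\psi_1$ is zero. The terms $pq$ can be absorbed into $z$, so we may assume that $\psi_1$ is diagonal in the basis $S$. Since $\eps$ divides $\mu_2$, \eqref{eq:obs} shows that $\psi_2$ annihilates $I$. It is therefore diagonal as well, by Lemma~\ref{lem:quadric}. After adjusting $\mu$ we have
\[
\psi_i=\sum_{q\in S\setminus\{p\}}c_{iq}\,q^2.
\]
Now \eqref{eq:obs} gives $Q(z)=0$ for every $Q\in I$. By \eqref{eq:cross}, $(c_{1q},c_{2q})=c_qm(q)$ for some scalar $c_q$ whenever $q\in T\setminus\{p\}$. The terms with $q\in J$ vanish on $N_J$. Thus the admissible map $\varphi-\eps^j\sum c_q\chi_q$ equals $\ell\cdot f\mapsto\mu\cdot f(z)$. This proves $(*_{j+1})$.
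\end{proof}

The \emph{quadric hull} of $C$ is the intersection of the quadrics containing it.

\begin{lemma}\label{lem:hull}
Suppose $C$ is linearly normal and $\gamma\leq n-3$. If $C$ lies in a component of its quadric hull of dimension at least two, then it lies on a surface of degree at most $n-1+\gamma$. This is the case whenever Theorem~\ref{thm:points} applies.
\end{lemma}

\begin{proof}
By linear normality, every quadric through $\Gamma$ lifts to one through $C$. If Theorem~\ref{thm:points} applies, a general point of $C$ therefore lies on a component of the hull of dimension at least two. One such component contains $C$.

Choose a surface containing $C$ in this component, and let $X$ be its general hyperplane section. Then $X$ and $\Gamma$ lie on the same quadrics. Taking a further hyperplane section gives
\[
2n-1+\gamma=h_X(2)\geq n+\min\{\deg X,\,2n-3\},
\]
where $h_X$ is the Hilbert function. Hence $\deg X\leq n-1+\gamma$.
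\end{proof}

\section{Surfaces of small degree}\label{sec:surfaces}

\subsection{Scrolls and adjunction}

Let $n\geq6$. Let $\Sigma$ be a surface of degree $s=n-1+\beta\leq2n-3$ spanning a projective space of dimension at least $n$. Let $Y$ be the minimal resolution of its normalisation, $H$ the pullback of the hyperplane class, and $K=K_Y$.

By Castelnuovo's bound, a general hyperplane section of $\Sigma$ has arithmetic genus at most $\beta$. So its smooth pullback $X\subset Y$ has genus $p\leq\beta$. Moreover, a curve of degree greater than $\beta$ on $\Sigma$ is not contained in the singular locus. It therefore has a strict transform on $Y$, which is isomorphic to it if it is smooth.

Since $K\cdot H=2p-2-s<0$, the surface $Y$ is birationally ruled. Let $q$ be its irregularity, so that $K^2\leq8(1-q)$ unless $Y=\pr^2$.

\begin{lemma}[cf.~\cite{ho}]\label{lem:adj}
Either $K+H$ is nef, in which case
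\begin{equation}\label{eq:adj}
0\leq(K+H)^2=K^2+4p-4-s,
\end{equation}
or $Y$ is a \emph{scroll}: $(Y,H)=(\pr(E),\mO(1))$ for a globally generated rank two bundle $E$ of degree $s$ on a curve $B$ of genus $q=p$.
\end{lemma}

\begin{proof}
If $K+H$ is not nef, it is negative on a $K$-negative extremal ray. This ray is not spanned by a $(-1)$-curve, since $H$ is positive on those by minimality. Nor is $Y=\pr^2$, since $s>4$. So the ray is spanned by the fibre $F$ of a $\pr^1$-bundle, and $H\cdot F=1$.
\end{proof}

\begin{lemma}\label{lem:scroll}
Suppose $Y$ is a scroll, and write $\beta=q+c$. Let $C\subset Y$ be a curve with $C\cdot H=d$ and $C\cdot F=a\geq2$. Its arithmetic genus is given by \eqref{eq:scroll}, that is,
\begin{equation}\label{eq:sum}
p_a(C)=q+\sum_{l=1}^{a-1}(d-ls+q-1).
\end{equation}
If $h^1(E)>0$, there is an extension of line bundles $0\to L\to E\to A\to0$ with $L$ nonspecial, $\deg L\geq n$ and $\deg A\leq2c$. The section $\Theta$ corresponding to $A$ satisfies
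\[
0\leq C\cdot\Theta=d-a\deg L.
\]
If $q>c$ then $h^1(E)>0$, and so $d\geq a(s-2c)$.
\end{lemma}

\begin{proof}
The genus formula is adjunction. Since $h^0(E)\geq n+1$, Riemann--Roch gives $h^1(E)\geq q-c$.

Suppose $h^1(E)>0$, and let $A$ and $L$ be the image and kernel of a nonzero map $E\to K_B$. Then $A$ is globally generated and special, so $h^0(A)\leq q<n$ and $h^0(L)>0$. If $L$ were special, Clifford's theorem for $A$ and $L$ would give $n+1\leq s/2+2$, which is false. So $L$ is nonspecial, and $n+1\leq(\deg L+1-q)+q$. Also $h^1(A)=h^1(E)$, so Clifford's theorem gives $\deg A\leq2(q-h^1(E))\leq2c$. Finally, $\Theta\equiv H-(\deg L)F$, and $C\neq\Theta$ because $a\geq2$.
\end{proof}

\subsection{Bounding the genus}

We record some properties of $\pi_\alpha=\pi_\alpha(d,n)$. Its $l$th summand is $d-ls+\alpha-1$ when $d>ls$, and is $\max\{0,\lf(d-ls)/2\rf+\alpha\}$ otherwise. The first two summands are
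\begin{equation}\label{eq:two}
d-n\quad\text{and}\quad\max\{d-2n+1-\alpha,\ \lf(d-2n+2)/2\rf\}.
\end{equation}
Comparing summands shows that $\pi_\alpha(d,n)$ is nonincreasing in $\alpha$ and in $n$, and that $\pi_{\alpha-1}(d,n+1)\leq\pi_\alpha(d,n)$.

\begin{prop}\label{prop:bound}
Let $\alpha\leq(n+1)/3$ and $\beta\geq\alpha$. A smooth curve $C\subset\Sigma$ of degree $d>2n+2\beta$ has genus $g\leq\pi_\alpha$.
\end{prop}

\begin{proof}
Suppose $Y$ is a scroll. If $a=1$, then $g=q<d-n$. Otherwise \eqref{eq:sum} reads
\[
g=\sum_{l=1}^{a-1}(d-ls+\beta-1)+q-(a-1)c.
\]
If $q\leq c$, this is at most $\pi_\beta$. If $q>c$, then $d-as\geq-2ac$, so the $a$th summand of $\pi_\beta$ is at least $\beta-ac=q-(a-1)c$. In both cases $g\leq\pi_\beta\leq\pi_\alpha$.

Now suppose $K+H$ is nef. The adjunction sequence gives $g\leq q+h^0(K+C)$. Restricting repeatedly to $X$, and using Riemann--Roch and Clifford's theorem, we get
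\[
g\leq q+\sum_{l\geq1}h^0\big(X,K_X+(C-lH)|_X\big)\leq q+\pi_\beta.
\]
If $q>0$, then \eqref{eq:adj} gives $3\beta\geq n-5+8q\geq3\alpha-6+8q$. As $\beta-\alpha$ is an integer, it is at least $q$. By \eqref{eq:two} and $d>2n+2\beta$, we have $\pi_\alpha-\pi_\beta\geq\beta-\alpha$. The result follows.
\end{proof}

\section{Curves of high genus}\label{sec:high}

The following implies Theorem~\ref{thm:intro} by projection.

\begin{thm}\label{thm:surface}
Let $n\geq200$ and $1\leq\alpha\leq(n+1)/3$. Let $C\subset\pr^n$ be smooth and nondegenerate, of degree $d>2n$ and genus $g>\pi_\alpha(d,n)$. In its embedding by the complete series $|\mO_C(1)|$, the curve $C$ lies on a surface of degree at most $n+\alpha-2$.
\end{thm}

Theorem~\ref{thm:points} does not apply when $e_2$ is small. We treat that case first, by passing to the residual series. Write $H$ also for $\mO_C(1)$.

\subsection{The residual series}

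\begin{prop}\label{prop:residual}
Let $C\subset\pr^n$, $n\geq200$, be smooth, nondegenerate and linearly normal. Write $h^1(H)=r+1$ and $d=2n+r+\delta$. Suppose
\[
0\leq\delta\leq(n-2)/3\quad\text{and}\quad\delta<r\leq0.8n.
\]
Then $C$ lies in a component of its quadric hull of dimension at least two.
\end{prop}

\begin{proof}
We have $g=n+2r+\delta+1$ and $\deg(K_C-H)=3r+\delta<4r$. We will find a covering $C\to B$ whose general fibre $D$ contains three collinear or five coplanar points. Each such fibre meets a line or conic contained in the hull. Infinitely many of these curves lie in one component, which then contains $C$. By Riemann--Roch, a divisor $D$ of degree $a$ imposes
\begin{equation}\label{eq:cond}
a-\big(h^0(K_C-H+D)-(r+1)\big)
\end{equation}
conditions on hyperplanes. When $a\geq2$, this number is at least two.

Suppose $|K_C-H|$ is not birational. Its moving part is pulled back by a covering of degree $a\in\{2,3\}$ from a complete series of dimension $r$ and degree less than $2r$. That series is nonspecial by Clifford's theorem, so \eqref{eq:cond} is at most $a-1$. Hence $D$ consists of three collinear points.

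Suppose instead that $|K_C-H|$ is birational onto $C'\subset\pr^r$. Then $C'$ is linearly normal of degree $d'\leq3r+\delta$. We have $r\geq3$, since a plane curve of degree at most $7$ has genus less than $n$. Let $e'_l$ and $\gamma'$ be the invariants of its hyperplane section. By \eqref{eq:cast}, $e'_2>0$ and
\[
e'_1\leq2r+\delta,\quad e'_2\leq r+\delta+1-\gamma',\quad e'_3\leq\max\{0,\delta+2-\gamma'\},\quad e'_4\leq2,\quad e'_5=0.
\]
Thus $n-1\leq e'_2+e'_3$. Since $r<n$, this forces $e'_2\geq r$ and $\gamma'<\delta+2$, and then
\begin{equation}\label{eq:slack}
r-2\gamma'\geq n-2\delta-4\geq(n-8)/3.
\end{equation}
Let $k'$ be least with $\binom{k'+1}2\geq r+\gamma'$. Then $k'(k'-1)<2.4n$, so $k'\leq n/8$. By \eqref{eq:slack}, $\min\{e'_2,r-k'\}\geq2\gamma'+k'$. Theorem~\ref{thm:points}(B) and Lemma~\ref{lem:hull} put $C'$ on a surface of degree $s'\leq r-1+\gamma'$.

Apply \S\ref{sec:surfaces} to this surface, with $r$ in place of $n$. Inequality \eqref{eq:adj} would give $3\gamma'\geq r-6$, which contradicts \eqref{eq:slack} because $r<n-20$. So its model is a scroll $\pr(E)\to B$. Let $q$ be the genus of $B$ and let $a$ be the degree of $C\to B$. Then $a\geq2$, as $g>q$. If $a\geq6$, then \eqref{eq:sum} and $s'\geq r-1+q$ give
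\[
g\leq\sum_{l=1}^5\big(3r+\delta-1-l(r-1)\big)=5\delta+10.
\]
This is impossible, since $g\geq n+3\delta+3$. So $2\leq a\leq5$.

Let $D$ be the fibre over a general point $x\in B$. Since $a\geq2$, the space $H^0(E(x))$ injects into $H^0(K_C-H+D)$. If $h^1(E)=0$, then $h^0(E(x))\geq r+3$, so \eqref{eq:cond} is at most $a-2$. Then $D$ consists of four collinear or five coplanar points. If $h^1(E)>0$, Lemma~\ref{lem:scroll} gives a nonspecial $L\subset E$ with $ar\leq a\deg L\leq d'<4r$. Thus $a\leq3$ and $h^0(E(x))\geq r+2$, so $D$ consists of three collinear points.
\end{proof}

\subsection{Finding the surface}

\begin{proof}[Proof of Thm.~\ref{thm:surface}]
Let $n'=\dim|H|$. By \eqref{eq:two}, $g\geq d-n+2$, so $H$ is special and is not canonical. Clifford's theorem gives $d>2n'$. By Castelnuovo's bound and the monotonicity of $\pi$, we have $n'<n+\alpha$, and we may replace $(n,\alpha)$ by $(n',\alpha+n-n')$. So assume that $C$ is linearly normal. Note that $e_2>0$.

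If $\gamma\geq2\alpha$, then \eqref{eq:cast} with $j=2$ gives
\[
e_l\leq\max\{0,\ d-n-(l-1)(n-1+\alpha)\}
\]
for all $l$, and hence $g\leq\pi_\alpha$. So $\gamma\leq2\alpha-1<2n/3$. Let $k$ be least with $\binom{k+1}2\geq n+\gamma$. Then $k(k-1)<2(n+\gamma)$, which gives $k\leq n/7$ and $\sigma=n-k\geq\gamma+1$.

We claim that $C$ lies on a surface of degree at most $n-1+\gamma$, and that $e_2\geq\gamma+2$. If (A) or (B) holds, the first assertion is Lemma~\ref{lem:hull}. The second is immediate under (B), and follows from $e_2\geq n$ under (A).

Suppose both fail. If $e_3=0$, then $\pi_\alpha<g\leq d-n+e_2$ and \eqref{eq:two} give $\gamma<\alpha$. If $e_3>0$, then $e_3<\sigma$, so $e_4=0$, and $2e_3\leq e_2-n+k$. Using the first three summands of $\pi_\alpha$, we obtain
\[
(e_2+\gamma-\alpha)+\frac{e_2+\gamma-\alpha-n+1}2<g-(d-n)\leq e_2+\frac{e_2-n+k}2.
\]
In either case $\gamma<\alpha+k/3\leq0.39n$. Hence $k(k-1)<2.78n$, and so $k\leq0.122n$ since $n\geq200$. It follows that
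\[
2\gamma+2k<\tfrac23(n+1)+\tfrac83k\leq n.
\]
The failure of (B) therefore means that $e_2<2\gamma+k$.

Write $h^1(H)=r+1$ and $d=2n+r+\delta$, so that $g=d-n+r+1$. Since $e_2<n-1$, we have $e_3=0$. Thus $r+1\leq e_2$, or equivalently $\delta\geq\gamma$. The inequality $g>\pi_\alpha$ and \eqref{eq:two} give $\delta\leq\alpha-1$ and $r>\delta$. In particular $e_2\geq\gamma+2$ and $r<2\gamma+k<0.8n$. Proposition~\ref{prop:residual} and Lemma~\ref{lem:hull} now prove the claim.

Let $n-1+\beta$ be the degree of the surface, so that $\beta\leq\gamma$. Then $d=2n-1+\gamma+e_2>2n+2\beta$, and Proposition~\ref{prop:bound} gives $\beta<\alpha$.
\end{proof}

\section{The possible degrees and genera}\label{sec:list}

In this section $n\geq200$, $d>2n$ and $\alpha=\lf(n+1)/3\rf$. Let $s_0=n-1+\alpha\leq4n/3$. We will use the estimate
\begin{equation}\label{eq:lower}
\pi_\alpha\geq\sum_{l\geq0}\max\{0,d-n-ls_0\}\geq\frac{(d-n)^2}{2s_0}+\frac{d-n}2>\frac{d^2}{5n}.
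\end{equation}

\subsection{Necessity}

\begin{prop}\label{prop:nec}
If $(d,g)$ occurs in $\pr^n$ and $g>\pi_\alpha$, then \textnormal{(ii)} or \textnormal{(iii)} of Theorem~\ref{thm:main} holds.
\end{prop}

\begin{proof}
Let $(Y,H)$ be the model of the surface from Theorem~\ref{thm:surface}. Its degree satisfies $s\leq n+\alpha-2$, so $3s\leq4n-5$.

If $Y$ is a scroll, then $a\geq2$ because $g>q$. Lemma~\ref{lem:scroll} gives all of (ii) except the last condition. If $q>c=0$, the section $\Theta$ is contracted to a point. Since $C$ is embedded, $d-as=C\cdot\Theta\leq1$.

Otherwise $M=K+H$ is nef. As $p\leq s+1-n$, \eqref{eq:adj} gives $0\leq M^2\leq K^2-5$. So $Y$ is rational and $M^2\leq4$. If $M^2>0$, Kawamata--Viehweg vanishing gives $0\leq\chi(K+M)=M^2+2-p$. Then $p\leq6$ and $s\leq28$, which is impossible. Thus $M^2=0$, and $M\not\equiv0$ since $s>9$.

By the base point free theorem, $M$ defines a fibration over $\pr^1$. Its general fibre $F$ is rational with $H\cdot F=2$, and $M\equiv(p-1)F$. Put $b=p+1$ and $\nu=8-K^2\geq0$. Then
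\[
H\equiv-K+(b-2)F,\qquad s=4b-\nu,\qquad n=3b+2-\nu-c,
\]
where $c=s+1-n-p\geq0$. The inequality $3s\leq4n-5$ becomes $\nu+4c\leq3$. So $c=0$ and $\nu\leq3$.

The surface $Y$ is obtained from a Hirzebruch surface by $\nu$ blowups, with total exceptional divisors $E_i$. Let $a=C\cdot F$ and $m_i=C\cdot E_i$. Then $0\leq m_i\leq a$, since $E_i$ and $F-E_i$ are effective and vertical. Numerically,
\[
C\equiv-\frac a2K+\frac{d-ab-2a+a\nu/2}{2}\,F+\sum_i\Big(m_i-\frac a2\Big)\Big(\frac F2-E_i\Big),
\]
and adjunction gives \eqref{eq:conic}. Finally $a\geq3$, since otherwise $g\leq d/2<\pi_\alpha$.
\end{proof}

\subsection{Curves on scrolls}

For existence it suffices to construct a smooth curve spanning a projective space of dimension at least $n$, since we may then project it isomorphically to $\pr^n$.

\begin{prop}\label{prop:scroll}
If $g>\pi_\alpha$ and \textnormal{(ii)} holds, then $(d,g)$ occurs in $\pr^n$.
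\end{prop}

\begin{proof}
We use $Y=\pr(A\oplus L)$ over a curve $B$ of genus $q$, where $\deg A+\deg L=s$. We first choose $A$.

If $q\leq c$, take $\deg A=\lf s/2\rf$. Both degrees are at least $2q+1$, so $H$ is very ample and $h^0(H)=n+1+c-q$. We claim that $a<a_0:=2d/(s+1)$, so that $d>a\deg L$. Indeed $a_0\geq3$ and $8q\leq s+1$. So the right side of \eqref{eq:scroll} decreases for $a\geq a_0$, and its value at $a_0$ is at most
\[
\frac{a_0^2}2+a_0q\leq\frac{2d^2}{n^2}+\frac d4<\frac{d^2}{5n}.
\]
The claim follows from \eqref{eq:lower}.

If $q>c=0$, take $A=\mO_B$. If $q>c>0$, take $B$ hyperelliptic and let $A$ be the $c$th power of its $g^1_2$. In both cases $\deg L=s-2c\geq2q+1$ and $h^0(H)=n+1$. The system $|H|$ embeds the complement of the section $\Theta$ corresponding to $A$, separates it from $\Theta$, and maps $\Theta$ by $|A|$.

Choose disjoint reduced divisors $D,D'$ on $B$ of degrees $d-a\deg L\geq0$ and $d-a\deg A>0$. When $q>c>0$, choose $D$ to contain no conjugate pair. As the Jacobian is divisible, we can choose $L$ with $a(L-A)\sim D'-D$. Let $x,y$ be equations for the sections corresponding to $A,L$, and let $f,f'$ be equations for $D,D'$. The curve
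\[
C=\{fy^a+f'x^a=0\}
\]
is a smooth connected cyclic cover of $B$, totally ramified over $D+D'$. It has degree $d$ and genus \eqref{eq:scroll}.

It remains to check, when $q>c$, that $|H|$ embeds $C$ along $C\cap\Theta$. These points lie over $D$, and they have distinct images; when $c=0$ there is at most one. At each of them $C$ is tangent to a fibre, and the fibres are embedded as lines.
\end{proof}

\subsection{Curves on conic bundles}

The use of sums of squares below goes back to Gruson--Peskine \cite{gp}. The surfaces are those of \cite{ci,pa}.

\begin{lemma}\label{lem:conic}
Suppose \eqref{eq:conic} holds with $a\geq3$, $0\leq\nu\leq7$, $0\leq m_i\leq a$ and $3b+2-\nu\geq n$. If $g\geq d^2/(5n)$, then $(d,g)$ occurs in $\pr^n$.
\end{lemma}

\begin{proof}
Since $g>0$, \eqref{eq:conic} gives $d-ab>-3a$, so $a<3d/(n-11)$. It follows that
\[
d-ab>\max\Big\{a,\sum m_i\Big\},
\]
for otherwise $2g\leq7a^2<2d^2/(5n)$.

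Suppose first that $2x:=d-ab+\sum m_i$ is even. Let $F,G$ be the rulings of $\pr^1\times\pr^1$, and blow up $\nu$ points on distinct members of $|F|$. For every set $J$ of indices, the class $G+\sum_{i\in J}(F-E_i)$ is base point free. Indeed, any base point lies on one of the curves $F-E_i$, and the strict transform of the graph of an interpolating polynomial avoids them. As $b>\nu$, it follows that $H=2G+bF-\sum E_i$ is very ample. Also $h^0(H)\geq3b+3-\nu$.

Since $x>\sum m_i$, the class $aG+xF-\sum m_iE_i$ is a sum of $a$ of these free classes and a positive multiple of $F$. Its square is positive, so its general member is smooth and connected. This curve has degree $d$ and genus $g$, and it is nondegenerate because $a>H\cdot F$.

The parity condition follows from \eqref{eq:conic} when $a$ is even. When $a$ is odd and $\nu>0$, we can arrange it by replacing $m_1$ with $a-m_1$. In the remaining case $\nu=0$, and $a$ and $d-ab$ are odd. Here we use the Hirzebruch surface $\mathbb F_1$ with a section $G$ of square $1$, the very ample class $2G+(b-1)F$, and a general member of $|aG+\frac12(d-ab-a)F|$.
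\end{proof}

\begin{prop}\label{prop:conic}
If \textnormal{(i)} or \textnormal{(iii)} holds, then $(d,g)$ occurs in $\pr^n$.
\end{prop}

\begin{proof}
If (iii) holds and (i) fails, apply Lemma~\ref{lem:conic} and \eqref{eq:lower}. So assume (i).

By Knutsen \cite[Thm.~1.1]{kn}, whenever $0\leq g<d^2/(4n-4)$ and $(d,g)\neq(2n-1,n)$, there is a smooth curve of degree $d$ and genus $g$ on a K3 surface of degree $2n-2$ in $\pr^n$. It is nondegenerate since $d>2n-2$. We may therefore assume $d^2/(5n)\leq g\leq\pi_\alpha$.

Write each integer $s\geq s_0$ as $4b-\nu$ with $4\leq\nu\leq7$. The number $3b+2-\nu$ is nondecreasing in $s$. At $s=s_0$ we have $b=\alpha+1$, and this number equals $n$. Define
\[
2g_s(a)=(a-1)(d-ab-2)+\nu\lf a^2/4\rf.
\]
Direct calculation gives
\[
g_{s_0}(2j+1)=\sum_{l=1}^j(d-ls_0+\alpha-1),\qquad
g_{s_0}(2j+2)=g_{s_0}(2j+1)+\frac{d-(j+1)s_0}2+\alpha.
\]
Take $j=\lf(d-1)/s_0\rf\geq1$. The summands of $\pi_\alpha$ with $l>j+1$ vanish, so $g\leq g_{s_0}(a)$ for some $a\in\{2j+1,2j+2\}$.

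Fix this $a$ and put $A=\lf a^2/4\rf$. The difference $2g_s(a)-2g_{s+1}(a)$ is either $A$ or $a(a-1)-3A$, so it is at most $A$. Since $g_s(a)\to-\infty$ as $s\to\infty$, there is $s\geq s_0$ with
\[
0\leq\Delta:=2g_s(a)-2g<A.
\]
If $a$ is even, write $\Delta=\sum_{i=1}^4v_i^2$ by Lagrange's theorem. If $a$ is odd, then $\Delta$ is even, and Gauss's theorem on triangular numbers gives $\Delta=\sum_{i=1}^3v_i(v_i+1)$. In both cases we may take $0\leq v_i\leq\lf a/2\rf$. Set the remaining $v_i$ equal to zero and put $m_i=\lf a/2\rf-v_i$. Then \eqref{eq:conic} holds, and Lemma~\ref{lem:conic} applies.
\end{proof}

Propositions~\ref{prop:nec}, \ref{prop:scroll} and \ref{prop:conic} together prove Theorem~\ref{thm:main}.

\end{document}
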